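\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Poisson statistics for warped products and $G$-manifolds]{Poisson statistics for the generic spectrum of warped products and $G$-manifolds}
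\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be any closed Riemannian manifold and let $m\geq3$. We prove that, for almost every flat $m$-torus and almost every warping function in a Gaussian ensemble of class $C^k$, $k<m$, the distinct Laplace eigenvalues of the warped product have the local statistics of a Poisson process. In particular, their spacings are exponentially distributed. More generally, this holds for almost every metric on $B\times\T^m$ invariant under $G=\T^m\rtimes\Z_2$. The geodesic flow need not be integrable. Some bound on $k$ is necessary: over a circle the conclusion fails for every invariant metric of class $C^{m+1}$.
\end{abstract}
\maketitle

\section{Introduction}

Uhlenbeck~\cite{U} proved that the Laplacian of a generic metric on a closed manifold has simple spectrum. If the metric is required to be invariant under a compact group $G$, the most one can hope for is that the eigenspaces be irreducible. Zelditch~\cite{Z} raised this problem and solved it for a class of finite covers. Schueth~\cite{Sch} treated certain compact Lie groups, and Marrocos and Gomes~\cite{MG} used warped products to pass from a homogeneous space $G/K$ to $B\times G/K$. Generic irreducibility has since been proved for free torus actions~\cite{CJLS} and for all finite groups~\cite{MS}; see also~\cite{BM} on principal bundles.

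According to these theorems, eigenvalues belonging to different representations are generically different. Physicists expect much more, namely that such eigenvalues ignore each other. This leads to the following question.

\emph{How are the eigenvalues of a generic $G$-invariant metric distributed on the scale of their mean spacing?}

If $\dim G>0$, the spectrum is a superposition of infinitely many series, each of density zero. If the series behave independently, their union should look like a Poisson process, whatever the dynamics of the geodesic flow. This is the superposition principle of Rosenzweig and Porter~\cite{RP}. For integrable flows the same prediction is the Berry--Tabor conjecture~\cite{BT}.

We prove the prediction for $M=B\times\T^m$, where $B$ is an arbitrary closed manifold, $m\geq3$, and $G=\T^m\rtimes\Z_2$ acts on the torus by translations and inversion. Start from any invariant metric with smooth base metric and H\"older fiber metrics. Apply a random unimodular matrix to the fibers, and multiply their lengths by $e^W$, where $W$ is a Gaussian function on $B$ of regularity $r<m$. Theorem~\ref{main} says that, almost surely, the distinct eigenvalues $x_1<x_2<\cdots$, rescaled by Weyl's law, have Poisson local statistics. In particular,
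\begin{equation}\label{spacing}
\lim_{N\to\infty}\frac1N\,\#\{j\leq N:\ x_{j+1}-x_j>s\}=e^{-s}\qquad(s>0).
\end{equation}
Warped products with flat torus fiber are a special case, and such metrics are dense among the invariant $C^k$ metrics for $k\leq m-1$; see Corollaries~\ref{cor1} and~\ref{cor2}. This range is optimal up to the single value $k=m$, since the law always fails for $B=S^1$ and $k=m+1$ (Proposition~\ref{sharp}).

To our knowledge, \eqref{spacing} was not known for any closed Riemannian manifold. The closest earlier work is of two kinds. For flat tori and boxes, where the eigenvalues are values of a quadratic form, there are results on correlations of bounded order by Sarnak~\cite{Sa}, VanderKam~\cite{V}, Eskin, Margulis and Mozes~\cite{EMM}, Aistleitner, Blomer and Radziwi\l\l~\cite{ABR}, and Kim, Marklof and Welsh~\cite{KMW}. Full Poisson laws are known in models with much built-in independence: lattice points near a rough random curve~\cite{Si,Ma}, random lattices of growing dimension~\cite{So}, and localized random Schr\"odinger operators~\cite{Mi,DE}. Here there is neither a formula for the eigenvalues nor localization.

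The idea is to move one eigenvalue at a time. Given an eigenvalue, we pick a small ball in $B$ with probability equal to the mass of its eigenfunction there. We then alter $W$ in that ball so that this eigenvalue moves by a prescribed number of mean spacings and its neighbors stay in place. The operation almost preserves the law of $W$, and this forces Mecke's identity~\cite{Me}, which characterizes the Poisson process. Because of the way the ball is picked, no delocalization of eigenfunctions is needed. Deducing a Poisson law from invariance under motions of the points is in the spirit of Kallenberg~\cite{Ka}. We also need a gap estimate within each series, Theorem~\ref{gap}. Its first step adapts the spectral averaging of~\cite{CGK,HK}, and the plan of first bounding clusters and then splitting them is that of Dietlein and Elgart~\cite{DE}.

\section{Spectrum of Warped Products with Torus Fiber}

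This section sets up the model and collects the perturbation theory that we need. Let $(B^n,g_B)$ be a smooth closed connected Riemannian manifold, $n\geq1$. Let $m\geq3$, $\T^m=\R^m/2\pi\Z^m$ and $M=B\times\T^m$. A H\"older continuous map $Q$ from $B$ to the positive definite $m\times m$ matrices defines a metric $g_B+Q$ on $M$. It is a warped product when $Q=f^2Q_0$ with $Q_0$ constant. The Laplacian is defined by the Dirichlet form.

Fix $0<r<m$ and put $\sigma=r+n/2$. Let $\phi_j$ be an orthonormal eigenbasis of $-\Delta^B$, with eigenvalues $\beta_j$, and let $X_j$ be independent standard Gaussians. For $S\in SL_m(\R)$ set
\begin{equation}\label{model}
W=\sum_j(1+\beta_j)^{-\sigma/2}X_j\phi_j,\qquad g_{S,W}=g_B+e^{2W}S^TQS.
\end{equation}
Almost surely $W\in C^s$ for all $s<r$. Its Cameron--Martin space is the Sobolev space $H^\sigma(B)$, whose norm we denote by $\|\cdot\|_\sigma$; see~\cite{Bo} for Gaussian measures.

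Write $Q=e^{2w_0}A^{-1}$ with $\det A=1$, and put $w=w_0+W$ and $\cL=S^{-T}\Z^m$. Let $h>0$ be small. For $\xi\in\R^m$ define
\begin{gather*}
\rho=e^{mw},\qquad U=U_\xi=e^{-2w}\langle\xi,A\xi\rangle,\\
\fq(u,v)=\int_B\big(h^2\langle\nabla u,\nabla v\rangle+Uuv\big)\rho,\qquad \fb(u,v)=\int_Buv\rho .
\end{gather*}
We call this pair of forms the \emph{sector} $\xi$. It has eigenvalues $E_1\leq E_2\leq\cdots$, real $\fb$-orthonormal eigenfunctions $u_i$, and counting function $N_\xi(E)$.

By separation of variables, the spectrum of $-h^2\Delta$ for $g_{S,W}$ is the union of the spectra of the sectors $hk$, $k\in\cL$. The sectors $\pm hk$ coincide. A \emph{level} is a pair $\iota=(\pm k,i)$ with $k\in\cL\setminus\{0\}$, and $E_\iota,u_\iota$ are its eigenvalue and eigenfunction. Put
\[
\delta=h^{n+m},\qquad\gamma=(m-r)/3,\qquad e(u)=h^2|\nabla u|^2+u^2 .
\]
The mean spacing of the levels is of order $\delta$. The spectrum depends on $S$ only through $\cL$, so we take $\cL$ to be a Haar distributed unimodular lattice, independent of $W$.

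Fix $0<\alpha<\min(r,1)$ with $Q\in C^\alpha$, and fix an integer $K$. Let $\cW$ be the ball of radius $K+3$ in $C^\alpha$, and let $\zeta(w)=\min(1,(K+1-\|w\|_{C^\alpha})_+)$. We write $\mathbf P,\mathbf E$ for probability and expectation, and
\[
\EE Y=\mathbf E[\zeta(w)Y].
\]
All estimates are for small $h$ and are uniform in $w\in\cW$. Only sectors with $E_1\leq20$ matter, so $|\xi|\leq C$ throughout. Note that $U\asymp|\xi|^2$, and that $\int e(u_i)\leq C$ if $E_i\leq20$.

We use three standard facts. The first is Weyl's law in a sector. Dirichlet--Neumann bracketing on cells of diameter $h^{1/2}$, on which the coefficients are constant up to $O(h^{\alpha/2})$, gives for some $c>0$
\begin{equation}\label{weyl}
N_\xi(E)=\frac{\mathsf v_n}{(2\pi h)^n}\int_B(E-U_\xi)_+^{n/2}+O(h^{c-n})\qquad(E\leq20).
\end{equation}
Here $\mathsf v_n$ is the volume of the unit ball of $\R^n$.

The second is the variational formula. The derivative of $\fq-E\fb$ along $w+t\psi$ is
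\begin{equation}\label{var}
T_\psi(u,v)=\int_B\Big[m\big(h^2\langle\nabla u,\nabla v\rangle+(U-E)uv\big)-2Uuv\Big]\psi\rho .
\end{equation}
In $T_\psi(u_i,u_i)$ we take $E=E_i$ unless another value is specified. By analytic perturbation theory~\cite{Kato}, the functions $E_i(w+t\psi)$ are locally Lipschitz. For almost every $t$ their derivatives are $T_\psi(u_i,u_i)$, computed at $w+t\psi$ in a suitable eigenbasis.

The third consists of the formulas of Siegel and Rogers~\cite{Sie,R}. For Borel $F\geq0$,
\begin{equation}\label{rogers}
\mathbf E\sum_{k\in\cL\setminus\{0\}}F(k)=\int F,\qquad
\mathbf E\sum_{\substack{k,k'\in\cL\\ \text{linearly independent}}}F(k,k')=\iint F .
\end{equation}
The dependent pairs are $(av,bv)$ with $v\in\cL$ and $a,b$ coprime. Since $\sum|ab|^{-m/2}<\infty$, it follows that
\begin{equation}\label{variance}
\operatorname{Var}\sum_{k\in\cL\setminus\{0\}}F(k)\leq C\int F^2 .
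\end{equation}

Put $c_w=\frac12\mathsf v_{n+m}(2\pi)^{-n}\int_Be^{mw}$ and $D(E,w)=\partial_E\big(c_wE^{(n+m)/2}\big)$. After averaging over the lattice, Weyl's law holds on arbitrarily short intervals.

\begin{lemma}\label{density}
For fixed $w$ and every interval $I\subset[\frac14,10]$, the expected number of levels with $E_\iota\in I$ is $\delta^{-1}\int_I(D(E,w)+O(h^c))\,dE$ for some $c>0$.
\end{lemma}

\begin{proof}
By \eqref{rogers} and \eqref{weyl}, the expected number of levels below $E$ is
\[
\mathcal N(E)=\tfrac12h^{-m}\int N_\xi(E)\,d\xi=\delta^{-1}\big(c_wE^{(n+m)/2}+O(h^c)\big).
\]
For a unit vector $\theta$, let $\nu_i(E,\theta)$ be the eigenvalues of the form $\int(Eu^2-h^2|\nabla u|^2)\rho$ relative to $\int U_\theta u^2\rho$. Then $N_{\sqrt\nu\theta}(E)=\#\{i:\nu_i\geq\nu\}$, so $\mathcal N(E)$ is a constant multiple of $\int\sum_i(\nu_i)_+^{m/2}d\theta$.

The sum is the supremum of $\sum_j\big(\int(Ev_j^2-h^2|\nabla v_j|^2)\rho\big)_+^{m/2}$ over finite families $v_j$ orthonormal for the weight $U_\theta\rho$. Hence $\mathcal N$ is convex in $E$. Comparing $\mathcal N'$ with difference quotients of step $h^{c/2}$ proves the lemma.
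\end{proof}

\begin{lemma}\label{gauss}
Let $c>0$ and $\|\psi\|_\sigma\leq h^{2c}$. If $\cA$ is a Borel set and $|Y|\leq h^{-C}$ on $\cW$, then
\begin{gather*}
\mathbf P(w\in\cA)\leq2\,\mathbf P(w+\psi\in\cA)+O(h^\infty),\\
|\EE Y(w+\psi)-\EE Y(w)|\leq Ch^c\,\mathbf E[1_{\cW}|Y|]+O(h^\infty).
\end{gather*}
\end{lemma}

\begin{proof}
The law of $w-\psi$ has density $\mathcal R_\psi=\exp(-\langle W,\psi\rangle_\sigma-\frac12\|\psi\|_\sigma^2)$ with respect to that of $w$. Since $\langle W,\psi\rangle_\sigma$ is Gaussian with variance at most $h^{4c}$, we have $\mathbf E(|\mathcal R_{\pm\psi}-1|-h^c)_+=O(h^\infty)$. Moreover $\zeta$ changes by $O(h^{2c})$, because $H^\sigma\subset C^\alpha$.
\end{proof}

A change of $w$ within one wavelength acts like a perturbation of logarithmic rank. The iteration of Caccioppoli's inequality in the proof is borrowed from~\cite{BH}.

\begin{lemma}\label{rank}
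There is $c_0>0$ such that, if $w,w'\in\cW$ agree outside a ball of radius $c_0h$, then for every $N$ and every bounded $F$,
\[
\Big|\int_0^{19}F(E)\big(N_\xi(E;w')-N_\xi(E;w)\big)dE\Big|\leq C_N\big(|\log h|^n\|F\|_{L^1}+h^N\|F\|_\infty\big).
\]
\end{lemma}

\begin{proof}
Let $p$ be an integer and let $B_j$ be the concentric ball of radius $(1+j/p)c_0h$. For $c_0$ small, $\fq-E\fb$ is coercive on $H_0^1(B_p)$. Take the span of the eigenfunctions with eigenvalue at most $E$. Inside $B_p$, replace each of its elements by the weak solution with the same boundary values. This does not increase $\fq-E\fb$, and it is injective by coercivity. We obtain a space of dimension $N_\xi(E;w)$ on which $\fq\leq E\fb$ and whose elements solve the equation in $B_p$.

Take a grid of cubes of side $c_1h/p$ in normal coordinates, and require mean zero on each cube contained in $B_p$. These are $O(p^n)$ conditions. Under them, the inequalities of Caccioppoli and Poincar\'e give
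\[
\int_{B_j}e(u)\leq Cp^2\int_{B_{j+1/2}}u^2\leq Cc_1^2\int_{B_{j+1}}e(u).
\]
Fix $c_1$ with $Cc_1^2\leq\frac12$ and take $p\asymp(N+n)|\log h|$. Then $\int_{B_0}e(u)\leq h^{N+n}\fb(u,u)$, and the min--max principle yields
\[
N_\xi(E+Ch^{N+n};w')\geq N_\xi(E;w)-C_N|\log h|^n .
\]
The same holds with $w,w'$ exchanged. So the two counting functions differ by at most $C_N|\log h|^n$ plus the number of eigenvalues of the two problems in $(E,E+Ch^{N+n}]$. The integral of this number is $O(h^N)$.
\end{proof}

We also need first order perturbation theory with errors measured locally. In a fixed sector, let $J$ be a set of consecutive indices, and let $\cJ\subset[0,9]$ be the convex hull of $\{E_j:j\in J\}$. Assume that $\mathsf g=\min(1,\min_{j\notin J}\dist(E_j,\cJ))$ is positive. For an open set $\Omega\subset B$ and $\tau>0$, put $\|u\|_\Omega^2=\int_\Omega e(u)$ and
\begin{equation}\label{block}
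\mu=\sum_{j\in J}\|u_j\|_\Omega^2,\qquad
\Gamma=1+\sum_{j\notin J,\,E_j\leq20}\frac{\|u_j\|_\Omega^2}{\dist(E_j,\cJ)},\qquad
\omega=\tau\Gamma+\frac{\tau\mu}{\mathsf g}+|\cJ| .
\end{equation}

\begin{lemma}\label{pert}
Let $\psi$ vanish outside $\Omega$, with $|\psi|\leq\tau$, and suppose that $|J|\omega$ is smaller than a suitable constant. Define $T_\psi$ with any $E\in\cJ$.
\begin{enumerate}
\item[(i)] The eigenvalues $E_j(w+\psi)$, $j\in J$, remain separated from the others. They differ by $O(|J|\omega\tau\mu)$ from the ordered eigenvalues of the matrix $\mathsf H=(E_j\delta_{jl}+T_\psi(u_j,u_l))_{j,l\in J}$.
\item[(ii)] $\mu(w+\psi)=(1+O(|J|\omega))\mu(w)$. If $J=\{i\}$, then for a suitable choice of sign $\|u_i(w+\psi)-u_i\|_\Omega\leq C\omega\|u_i\|_\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\dist(z,\cJ)\leq\mathsf g/2$, and let $V$ be the change in $\fq-z\fb$ caused by $\psi$. For the seminorm $\|\cdot\|_\Omega$, the form $V$ has norm $O(\tau)$, and $V-T_\psi$ has norm $O(\tau^2+\tau|z-E|)$.

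Let $u'=p+v$ be a perturbed eigenfunction with eigenvalue $z$, where $p$ is its projection on the span of the $u_j$, $j\in J$. For all $j$,
\begin{equation}\label{coeff}
(E_j-z)\,\fb(u',u_j)=-V(u',u_j).
\end{equation}
Sum the resulting expansion of $v$. The terms with $E_j>20$ contribute a function $v_1$ with $\int_Be(v_1)\leq C\tau^2\|u'\|_\Omega^2$, since $E_j-z\asymp E_j+1$ for them. Hence
\[
\|v\|_\Omega\leq C\tau\Gamma\|u'\|_\Omega,\qquad \fb(v,v)\leq C\tau^2\|u'\|_\Omega^2\,\Gamma/\mathsf g .
\]
As $\|p\|_\Omega^2\leq\mu\,\fb(p,p)$, we get
\begin{equation}\label{vsmall}
\|v\|_\Omega\leq C\omega\|p\|_\Omega,\qquad\fb(v,v)\leq C\omega^2\fb(p,p).
\end{equation}
In particular $p\neq0$. Now \eqref{coeff} for $j\in J$ shows first that $\dist(z,\cJ)\leq C\tau\mu\leq\mathsf g/4$, and then that $|(\mathsf H-z)p|\leq C\omega\tau\mu|p|$. Applying the first bound to $t\psi$, $0\leq t\leq1$, we see that the perturbed eigenvalues within $\mathsf g/2$ of $\cJ$ are exactly those indexed by $J$.

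Let $\mathsf Z$ be the diagonal matrix of these eigenvalues, and let $\mathsf P$ have the corresponding vectors $p$ as columns. By \eqref{vsmall}, $\mathsf P^T\mathsf P=I+O(|J|\omega)$, and (ii) follows. Also $\mathsf{HP}-\mathsf{PZ}=O(|J|\omega\tau\mu)$. Write $\mathsf P=\mathsf O|\mathsf P|$ in polar form and put $\mathsf X=\mathsf O^T\mathsf{HO}-\mathsf Z$. Multiplying the last relation by $\mathsf O^T$ and adding its transpose gives $\mathsf X|\mathsf P|+|\mathsf P|\mathsf X=O(|J|\omega\tau\mu)$. Since $|\mathsf P|$ is close to $I$, the same bound holds for $\mathsf X$. This proves (i).
\end{proof}

\section{Genericity of Isolated Eigenvalues}

We say that an eigenvalue $E_i$ of a sector is \emph{isolated} if
\[
\sum_{j\neq i,\ E_j\leq20}|E_j-E_i|^{-1}\leq h^\gamma/\delta .
\]
It is then simple, and many mean spacings away from the rest of its sector. The aim of this section is to show that most eigenvalues are isolated. We first study the form \eqref{var} on balls slightly larger than a wavelength.

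Let $\eta=h^\varepsilon$ and $\Lambda=\eta^{-40}$. We take $\varepsilon>0$ so small that the fixed powers of $\Lambda$ occurring below are dominated by the fixed powers of $h$ that they multiply.

Let $\mathcal X$ be a maximal $h\Lambda/4$-separated subset of $B$. It has $O((h\Lambda)^{-n})$ points, and the balls $\Omega_x=B(x,h\Lambda)$, $x\in\mathcal X$, have bounded overlap. Partition $B$ into Borel sets $B_x\subset B(x,h\Lambda/2)$ and put
\[
\|u\|_x=\|u\|_{\Omega_x},\qquad\pi_x(u)=\int_{B_x}u^2\rho .
\]
For a normalized eigenfunction with eigenvalue at most $20$,
\begin{equation}\label{mass}
\sum_x\pi_x(u)=1,\qquad\pi_x(u)\leq C\|u\|_x^2,\qquad\sum_x\|u\|_x^2\leq C .
\end{equation}

Let $\cH$ be the space of real trigonometric polynomials on $\mathbb Y=(\R/2\pi\Lambda\Z)^n$ with frequencies $|q|\leq20$. It has dimension $O(\Lambda^n)$. Let $\cH_0$ be the subspace with frequencies $|q|\geq\eta^2$. Fix $\chi_0\in C_c^\infty(\{|y|<1\};[0,1])$ equal to $1$ for $|y|\leq\frac12$. Given $x\in\mathcal X$ and $\Phi\in\cH$, define $\psi_\Phi$, supported in $\Omega_x$, by
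\[
\psi_\Phi(\exp_x(hy))=\chi_0(y/\Lambda)^2\Phi(y),
\]
and write $T_\Phi=T_{\psi_\Phi}$. By Bernstein's inequality,
\begin{equation}\label{cm}
\|\psi_\Phi\|_\sigma\leq C\Lambda^{n/2}h^{-r}\|\Phi\|_\infty .
\end{equation}

\begin{lemma}\label{local}
Consider normalized eigenfunctions with eigenvalues $E\leq20$, and put $\kappa=E-U(x)$.
\begin{enumerate}
\item[(a)] Let $u,v$ belong to one sector, with $|\xi|\geq\eta$, and have eigenvalues within $1/\Lambda$ of the energy used in $T_\Phi$. Suppose that $\pi_x(u)\geq\eta^{13}(\|u\|_x^2+\|v\|_x^2)$. Then, for some $\Phi\in\cH$ of the form $\cos\langle q,y\rangle$ or $\sin\langle q,y\rangle$, the eigenvalues of the $2\times2$ matrix of $T_\Phi$ on $u,v$ differ by at least $\Lambda^{-n-1}\pi_x(u)$.
\item[(b)] If $|\xi|\geq\eta$, $\kappa\geq\eta$ and $\pi_x(u)\geq\eta\|u\|_x^2$, there is $\Phi\in\cH_0$ with $\|\Phi\|_\infty\leq1$ and $T_\Phi(u,u)\geq\eta^5\|u\|_x^2$.
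\item[(c)] Let $v_j$ be eigenfunctions, possibly of different sectors, which are orthogonal for a weight comparable to $1$. Then for $\Phi\in\cH_0$,
\[
\sum_j|T_\Phi(v_j,v_j)|\leq C\eta^{-1}\Lambda^{-1/3}\|\Phi\|_\infty\Big(\Lambda^n+\sum_j\|v_j\|_x^2\Big).
\]
\item[(d)] In each sector, the sum of $\pi_x(u_i)$ over the pairs $(i,x)$ with $\kappa<\eta$ is $O(\eta^{1/2}h^{-n})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\tilde u(y)=h^{n/2}\chi_0(y/\Lambda)u(\exp_x(hy))$ as a function on $\mathbb Y$. On $\Omega_x$ the coefficients of the equation are constant up to $O((h\Lambda)^\alpha)=O(\Lambda^{-1})$. Therefore $\|\tilde u\|_{H^1}\leq C\|u\|_x$ and $\|(\Delta+\kappa)\tilde u\|_{H^{-1}}\leq C\Lambda^{-1}\|u\|_x$. Let $\bar u$ be the part of $\tilde u$ with frequencies $|p|\leq5$. As $\kappa\leq20$,
\begin{equation}\label{helm}
\|\tilde u-\bar u\|_{H^1}+\|(\Delta+\kappa)\bar u\|_{L^2}\leq C\Lambda^{-1}\|u\|_x .
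\end{equation}
Freezing the coefficients in \eqref{var} and integrating by parts, we find for $u=v$, and also for $u,v$ as in (a),
\begin{equation}\label{frozen}
T_\Phi(u,v)=-\rho(x)\int_{\mathbb Y}(P\Phi)\,\bar u\bar v+O\big(\Lambda^{-1}\|\Phi\|_\infty\|u\|_x\|v\|_x\big),
\end{equation}
where $P=2U(x)-\frac m2\Delta$. If $|\xi|\geq\eta$, the maximum principle bounds $P^{-1}$ on $L^\infty$ by $C\eta^{-2}$.

Let $\Pi_t$ be the Fourier multiplier $\chi_0(q/2t)$, where we take $\chi_0$ even. It equals $1$ for $|q|\leq t$, vanishes for $|q|\geq2t$, and is bounded on $L^1$ and $L^\infty$ uniformly in $t$.

(a) One of the functions $f=\bar u^2-\bar v^2$ and $f=2\bar u\bar v$ satisfies $\|f\|_{L^1}\geq\frac12\|\bar u\|_{L^2}^2\geq c\pi_x(u)$. Take $\Phi=P^{-1}\Pi_{10}\sgn f$, so that $\int(P\Phi)f=\|f\|_{L^1}$. By \eqref{frozen},
\[
|T_\Phi(u,u)-T_\Phi(v,v)|+2|T_\Phi(u,v)|\geq c\pi_x(u).
\]
Now expand $\Phi$ in $O(\Lambda^n)$ sines and cosines, with coefficients $O(\eta^{-2})$.

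(b) Put $f=\bar u^2$. Apply the inequality $a^2\leq|a^2-b^2|+ab$ to $a=\sqrt\kappa|\bar u|$ and $b=|\nabla\bar u|$. With \eqref{helm} this gives
\[
\kappa\|f\|_{L^1}\leq\tfrac12\|\Delta f\|_{L^1}+\tfrac12\sqrt\kappa\,\|\nabla f\|_{L^1}+C\Lambda^{-1}\|u\|_x^2 .
\]
Let $f_1=f-\Pi_{\eta^2}f$. By Bernstein's inequality the first two terms on the right are at most $C\eta^2\|f\|_{L^1}+C\|f_1\|_{L^1}$. Hence $\|f_1\|_{L^1}\geq c\eta^2\|u\|_x^2$. By \eqref{frozen}, a multiple $-c\eta^2$ of $P^{-1}(\Pi_{10}-\Pi_{\eta^2})\sgn f_1$ has the required properties.

(c) Assume $\|\Phi\|_\infty=1$, and let $\Psi$ be $\Phi$ or $\Delta\Phi$. On the frequencies $|p|\leq5$, multiplication by $\Psi$ has matrix $\hat\Psi(p-p')$, where $\sum|\hat\Psi(q)|^2\leq C$. Write this matrix as $Y_1+[\Delta,Y_2]$, where $Y_1$ keeps the entries with $\big||p|^2-|p'|^2\big|\leq\Lambda^{-2/3}$. For fixed $q=p-p'$ with $|q|\geq\eta^2$ there are $O(\eta^{-2}\Lambda^{n-2/3})$ such entries. So the Hilbert--Schmidt norms satisfy
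\[
\|Y_1\|_{HS}\leq C\eta^{-1}\Lambda^{n/2-1/3},\qquad\|Y_2\|_{HS}\leq C\Lambda^{n/2+2/3}.
\]
Bessel's inequality gives $\sum_j\|Y\bar v_j\|^2\leq C\|Y\|_{HS}^2$ for every $Y$. Using $[\Delta,Y_2]=[\Delta+\kappa_j,Y_2]$, \eqref{helm} and Cauchy--Schwarz, we get
\[
\sum_j\Big|\int\Psi\bar v_j^2\Big|\leq C\big(\|Y_1\|_{HS}+\Lambda^{-1}\|Y_2\|_{HS}\big)\Big(\sum_j\|v_j\|_x^2\Big)^{1/2}.
\]
The claim follows from \eqref{frozen}.

(d) If $\kappa<\eta$, the part of $\tilde u_i$ with $|p|^2>2\eta$ has norm $O(\eta^{-1}\Lambda^{-1}\|u_i\|_x)$ by \eqref{helm}. By Bessel's inequality, the squared norms of the remaining parts have sum $O(\eta^{n/2}\Lambda^n)$ over $i$. Now sum over $x$.
\end{proof}

\begin{theorem}\label{gap}
There is $c_*>0$ such that, in every sector with $|\xi|\geq h^{c_*}$,
\[
\EE\,\#\{i:\ E_i\leq6,\ E_i\text{ is not isolated}\}\leq Ch^{c_*-n}.
\]
\end{theorem}

\begin{proof}
We take $c_*=\varepsilon$. Put $\tau_0=h^{r+\gamma}$, $\ell_0=\tau_0h^n$ and $\ell_1=h^{\gamma/2}\ell_0$. Call $E_i\leq6$ \emph{sparse} if
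\[
\#\{j:\ E_j\leq20,\ |E_j-E_i|\leq\ell\}\leq\eta^{-5}\ell/\ell_0\quad\text{for all }\ell\geq\ell_0 .
\]
Suppose that $E_i$ is sparse and has no other eigenvalue within $\ell_1$. Then it is isolated, because $\eta^{-6}/\ell_1\leq h^\gamma/\delta$. So it suffices to bound the number of eigenvalues that are not sparse, and the number of sparse ones with $E_{i+1}-E_i\leq\ell_1$.

\emph{Step 1: large clusters are rare.} Fix $\ell\in[\ell_0,1]$ and put $R=\eta^{-4}\ell/\ell_0$. Let $\vartheta(t)=\min(1,(2-|t|)_+)$ and, for $E\geq0$,
\[
F(E;w)=\min(1,(9-E)_+)\,\min\Big(1,\frac1R\sum_j\vartheta\Big(\frac{E_j(w)-E}{\ell}\Big)\Big).
\]
Then $\|F\|_{L^1}\leq Ch^{-n}\ell/R$. If $E_i\leq6$ has more than $R$ eigenvalues within distance $\ell$, then $F(E_i;w)=1$.

Take a partition of unity by $O(h^{-n})$ smooth functions $\psi_a\geq0$, supported in balls of radius $c_0h$, with $\|\psi_a\|_\sigma\leq Ch^{-r}$. Set
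\[
Y_a(w)=-\sum_iF(E_i;w)T_{\psi_a}(u_i,u_i),\qquad Y_a^*(w)=\sum_{E_i\leq9}\int\psi_a\,e(u_i).
\]
These do not depend on the choice of eigenbasis. We have $|Y_a|\leq CY_a^*$ and $\sum_aY_a^*\leq Ch^{-n}$. Since $T_1(u_i,u_i)=-2\int Uu_i^2\rho$,
\[
\sum_aY_a\geq c\eta^2\sum_iF(E_i;w).
\]

By Lemma~\ref{gauss}, we may replace $\EE Y_a(w)$ by the average of $\EE Y_a(w+t\psi_a)$ over $t\in[0,\tau_0]$. By Lemma~\ref{rank}, $F(\cdot;w+t\psi_a)-F(\cdot;w)=O(|\log h|^n/R)$, so we may then freeze $F$ at $t=0$. The two replacements cost
\[
O(h^{\gamma/3}+|\log h|^n/R)\,\mathbf E[1_\cW Y_a^*]+O(h^\infty).
\]
What remains is the expectation of
\[
-\frac1{\tau_0}\int_0^{\tau_0}\sum_iF(E_i(t);w)E_i'(t)\,dt
=\frac1{\tau_0}\int F(E;w)\big(N_\xi(E;w+\tau_0\psi_a)-N_\xi(E;w)\big)dE .
\]
By Lemma~\ref{rank} again, this is $O(|\log h|^n\eta^4)$. Summing over $a$ gives $\EE\sum_iF(E_i;w)\leq C|\log h|^n\eta^2h^{-n}$. Summing over dyadic $\ell$, we see that the expected number of eigenvalues that are not sparse is $O(\eta h^{-n})$.

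\emph{Step 2: a small gap produces a kink.} Let $E_i$ be sparse, with $E_{i+1}-E_i\leq\ell_1$. By the pigeonhole principle there is a set $J\ni i,i+1$ of at most $\eta^{-5}$ consecutive indices with $\cJ\subset[E_i-\ell_0,E_i+\ell_0]$ and $\mathsf g\geq\eta^6\ell_0$.

Define $\mu_x,\Gamma_x$ by \eqref{block} with $\Omega=\Omega_x$. Sparseness and \eqref{mass} give $\sum_x(\mu_x+\ell_0\Gamma_x+h^n)\leq C\eta^{-12}$. Hence the points $x$ with
\begin{equation}\label{goodx}
\pi_x(u_i)\geq\eta^{13}(\mu_x+\ell_0\Gamma_x+h^n)
\end{equation}
carry at least half of the mass of $u_i$. For such $x$ there is a dyadic number $\mu_0\in[h^n/\Lambda,\Lambda]$ with
\begin{equation}\label{A1}
\cJ\subset[0,7],\quad|\cJ|\leq2\ell_0,\quad\mathsf g\geq\ell_0/\Lambda,\quad\mu_0\leq\mu_x\leq2\mu_0,\quad\Gamma_x\leq\Lambda\mu_0/\ell_0 .
\end{equation}

Put $\tau_1=h^{\gamma/3}\ell_0/\mu_0$, $\tau_2=\Lambda^{n+3}\ell_1/\mu_0$ and $s(w)=\sum_{j\in J,\,j\leq i}E_j(w)$. Note that $\tau_2=o(\tau_1)$. Let $\psi=\psi_\Phi$, where $\Phi\in\cH$ is a sine or a cosine. Under \eqref{A1}, Lemma~\ref{pert} applies with $\tau=\tau_1$ and $\omega\leq C\Lambda h^{\gamma/3}$. It gives
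\begin{equation}\label{concave}
|s(w+t\psi)-\tilde s(t)|\leq\ell_1\qquad(|t|\leq\tau_1),
\end{equation}
where $\tilde s(t)$ is the corresponding sum of lowest eigenvalues of the matrix $(E_j\delta_{jl}+tT_\Phi(u_j,u_l))$. By Ky Fan's minimum principle $\tilde s$ is concave, and its Lipschitz constant is $O(\Lambda\mu_0)$.

Choose $\Phi$ by Lemma~\ref{local}(a) for $u_i,u_{i+1}$. In the minimum principle for $\tilde s(\pm t)$, use the vectors $u_j$, $j<i$, together with the best unit vector in the span of $u_i,u_{i+1}$. Adding the two bounds yields
\[
\tilde s(t)+\tilde s(-t)\leq2\tilde s(0)+2\ell_1-|t|\Lambda^{-n-2}\mu_0 .
\]
Therefore
\begin{equation}\label{A2}
2s(w)-s(w+\tau_2\psi)-s(w-\tau_2\psi)\geq5\ell_1 .
\end{equation}

\emph{Step 3: a concave function has few kinks.} Fix a label $(i,J,x,\mu_0,\Phi)$, and let $\cA$ be the set of $w\in\operatorname{supp}\zeta$ satisfying \eqref{A1} and \eqref{A2}. Since $\pi_x(u_i)\leq C\mu_0$, Step 2 shows that the number of sparse $E_i$ with $E_{i+1}-E_i\leq\ell_1$ is at most $C\sum\mu_01_\cA(w)$, summed over the labels.

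Let $w\in\cA$. If $|t|\leq\tau_1/2$ and $w+t\psi\in\cA$, then \eqref{concave} and \eqref{A2} give
\[
2\tilde s(t)-\tilde s(t+\tau_2)-\tilde s(t-\tau_2)\geq\ell_1 .
\]
The left side is nonnegative for all $t$, and its integral is $O(\Lambda\mu_0\tau_2^2)$. So these $t$ form a set of measure $O(\Lambda^{2n+7}h^{\gamma/6}\tau_1)$.

Next, let $\cA^+$ be the set of $w\in\cW$ for which the block $J$ is separated, lies in $[0,9]$, and has $\mu_x\geq\mu_0/2$. By Lemma~\ref{pert}, it contains $\cA+t\psi$ for $|t|\leq\tau_1$. By \eqref{cm}, $\|\tau_1\psi\|_\sigma\leq h^\gamma$. Averaging Lemma~\ref{gauss} over $|t|\leq\tau_1/4$, we obtain
\[
\mathbf P(\cA)\leq C\Lambda^{2n+7}h^{\gamma/6}\,\mathbf P(\cA^+)+O(h^\infty).
\]
For fixed $i,J,\Phi$ we have $\sum_{x,\mu_0}\mu_01_{\cA^+}\leq C|J|$ by \eqref{mass}. There are $O(\Lambda^{n+2}h^{-n})$ choices of $i,J,\Phi$. The total is $O(\Lambda^{3n+10}h^{\gamma/6-n})=O(\eta h^{-n})$.
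\end{proof}

From now on $c_*$ is fixed, and we choose a new $\varepsilon$ that is also small compared with $c_*$. Theorem~\ref{gap} and \eqref{rogers} give
\begin{equation}\label{noniso}
\EE\,\#\{\iota:\ E_\iota\leq6,\ \iota\text{ is not isolated}\}=O(h^{c_*}/\delta).
\end{equation}
Put $L=\eta^{-1}$. Two distinct levels are \emph{neighbors} if $|E_\iota-E_{\iota'}|\leq2L\delta$. Rogers' formula makes two sectors independent unless their lattice vectors are parallel. That case needs a separate argument.

\begin{lemma}\label{parallel}
The $\EE$-expected number of levels $(\pm k,i)$ with eigenvalue at most $5$ that have a neighbor $(\pm tk,j)$, $t\neq\pm1$, is $O(\eta/\delta)$.
\end{lemma}

\begin{proof}
By \eqref{rogers} we may discard the levels with $|hk|<\eta$, and those with $k\in b\cL$ for some integer $b>\eta^{-1}$. This leaves $O(\eta^{-3})$ rational values of $t$, all with $|t^2-1|\geq\eta$. Fix such a $t$, a vector $\xi$ with $|\xi|\geq\eta$, and indices $i,j$. It suffices to prove that
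\begin{equation}\label{par}
\mathbf P\big(\zeta(w)>0,\ E_i(\xi)\leq5,\ |E_i(\xi)-E_j(t\xi)|\leq2L\delta\big)\leq\eta^{-C}\delta .
\end{equation}
Indeed, summing over $t,i,j$ and using \eqref{rogers} then gives $\eta^{-C}h^{-n}$, which is $O(\eta/\delta)$.

Write $W=(1-\eta^{10})^{1/2}W'+\eta^5W''$, where $W',W''$ are independent copies of $W$, and put $w'=w-\eta^5W''$. By Fernique's theorem, $\|w-w'\|_{C^\alpha}\leq\eta^4$ outside an event of probability $O(h^\infty)$. Condition on $W'$, with $\|w'\|_{C^\alpha}\leq K+2$, and let $\theta=\xi/|\xi|$. Mollifying $e^{2w'}/\langle\theta,A\theta\rangle$ gives a function $\psi$ within $O(\eta^4)$ of it, with $\|\psi\|_\sigma+\|\nabla\psi\|_\infty\leq\eta^{-C}$.

Suppose that $\|w-w'\|_{C^\alpha}\leq\eta^4$. For an eigenfunction $u$ of bounded energy in the sector $\xi$, testing the equation against $\psi u$ gives
\[
T_\psi(u,u)=-mh^2\int u\langle\nabla u,\nabla\psi\rangle\rho-2\int\psi Uu^2\rho=-2|\xi|^2+O(\eta^4).
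\]
The same holds for $t\xi$. So on any line $w+s\psi$, within this ball and near the event in \eqref{par}, the difference $E_i(\xi)-E_j(t\xi)$ is monotone with speed at least $\eta^3$. Both eigenvalues vary by only $O(\eta^4)$ in the ball, so the event occupies a set of $s$ of measure $O(\eta^{-4}\delta)$. Apply Lemma~\ref{gauss} to $W''$ with the shifts $s\eta^{-5}\psi$, and average over $|s|\leq\eta^{C+6}$. This proves \eqref{par}.
\end{proof}

\section{Riemannian $G$-Manifolds with Poissonian Spectrum}

Let $G=\T^m\rtimes\Z_2$ act on the second factor of $M=B\times\T^m$ by translations and inversion. Thus $M=B\times G/\Z_2$, and the $G$-invariant metrics are exactly those of the form $g_B+Q$. Each level spans a two-dimensional irreducible representation of $G$.

Let $\lambda_1<\lambda_2<\cdots$ be the distinct eigenvalues of $-\Delta_g$ for an invariant metric $g$, and put
\[
x_j=\frac{\mathsf v_{n+m}\vol(M,g)}{2(2\pi)^{n+m}}\,\lambda_j^{(n+m)/2}.
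\]
We call $g$ \emph{Poissonian} if the point process $\{x_j-t\}_j$, with $t$ uniform in $[0,X]$, converges in law to the Poisson process of intensity one as $X\to\infty$. The main result is the following.

\begin{theorem}\label{main}
Let $(B,g_B)$ be a smooth closed connected Riemannian manifold of positive dimension, let $m\geq3$ and $0<r<m$, and let $Q$ be H\"older continuous. For almost every $S\in SL_m(\R)$ and almost every $W$, the metric $g_{S,W}$ of \eqref{model} is Poissonian.
\end{theorem}

The key point is that, seen from a typical level, the other levels form a stationary process. Fix a Lipschitz function $\chi:\R\to[0,1]$, supported in $[\frac12,5]$ and equal to $1$ on $[1,4]$.

\begin{lemma}\label{station}
Let $\varphi:\R\to[0,1]$ be supported in $[-L,L]$, with Lipschitz constant $O(1)$. Let $H(E,w)$ be bounded and Lipschitz on $[0,6]\times\cW$, with constants $O(1)$. Put
\[
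Z_\iota(y)=\prod_{\iota'\neq\iota}\Big(1-\varphi\Big(y+\frac{E_{\iota'}-E_\iota}\delta\Big)\Big),\qquad
I(y)=\delta\,\EE\sum_\iota\chi(E_\iota)H(E_\iota,w)Z_\iota(y).
\]
Then $I(y)-I(y')=O(\eta^{1/2})$ for $|y|,|y'|\leq L$.
\end{lemma}

\begin{proof}
Put $t=y-y'$. For a level $\iota$ that is simple in its sector, and a point $x\in\mathcal X$ with $\|u_\iota\|_x>0$, define
\[
\tau=\frac{\eta^{-7}\delta}{\|u_\iota\|_x^2},\qquad
\cC=\big\{\Phi\in\cH_0:\ \|\Phi\|_\infty\leq\tau,\ |T_\Phi(u_\iota,u_\iota)-t\delta|\leq\eta^2\delta\big\}.
\]
Consider the tuples $z=(w,\cL,\iota,x,\Phi)$. As reference measure take the law of $(w,\cL)$, times counting measure in $(\iota,x)$, times Lebesgue measure on $\cH_0$. Let $\fm$ be the measure with density
\[
\mathcal F(z)=\delta\,\zeta(w)\chi(E_\iota)\,\pi_x(u_\iota)\,\frac{1_\cC(\Phi)}{\vol\cC}.
\]
We set $\mathcal F=0$ if $\cC$ is undefined or has volume zero. The total mass of $\fm$ is $O(1)$. We study the map
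\[
\Theta z=(w+\psi_\Phi,\cL,\iota,x,\Phi).
\]

Let $\iota'$ be any isolated level with $E_{\iota'}\leq6$, possibly $\iota$ itself. Let $\omega_{\iota'}$ be the number $\omega$ of \eqref{block} for this single eigenvalue, the set $\Omega_x$ and the above $\tau$. The weight $\pi_x(u_\iota)$ cancels the denominator of $\tau$. So \eqref{mass} and the definition of isolation give
\begin{equation}\label{cancel}
\sum_x\pi_x(u_\iota)\,\tau\|u_{\iota'}\|_x^2\leq C\eta^{-7}\delta,\qquad
\sum_x\pi_x(u_\iota)\,\omega_{\iota'}\leq C\eta^{-7}h^\gamma .
\end{equation}

Call $(\iota,x)$ \emph{good} if $\iota$ is isolated, its sector has $|\xi|\geq\eta$, and
\[
E_\iota-U(x)\geq\eta,\qquad\pi_x(u_\iota)\geq\eta(\|u_\iota\|_x^2+h^n),\qquad\omega_\iota\leq h^{\gamma/2}.
\]
By \eqref{noniso}, Lemma~\ref{local}(d), \eqref{mass} and \eqref{cancel}, the other pairs contribute $O(\eta^{1/2})$ to $\delta\,\EE\sum\chi(E_\iota)\pi_x(u_\iota)$. For a good pair, Lemma~\ref{local}(b) provides $\Phi_0\in\cH_0$ with $\|\Phi_0\|_\infty\leq\tau/2$ and $T_{\Phi_0}(u_\iota,u_\iota)=t\delta$. In particular $\vol\cC>0$. Hence
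\begin{equation}\label{Im}
I(y)=\int HZ_\iota(y)\,d\fm+O(\eta^{1/2}).
\end{equation}
Moreover, for a good pair and $\Phi\in\cC$, Lemma~\ref{pert} gives
\begin{equation}\label{move}
E_\iota(w+\psi_\Phi)=E_\iota(w)+t\delta+O(\eta^2\delta).
\end{equation}

\emph{Step 1: $\Theta$ almost preserves $\fm$.} The measure $\fm'=(\Theta^{-1})_*\fm$ has density $\mathcal F(\Theta z)\mathcal R_{\psi_\Phi}$. It has the same total mass as $\fm$, so it suffices to bound this density from below.

Let $(\iota,x)$ be good and $\Phi\in\cC$. Then $\tau\leq C\eta^{-8}h^m$, so $\|\psi_\Phi\|_\sigma\leq h^{2\gamma}$ by \eqref{cm}. For each $x$, the functions $\psi_\Phi$ form a space of dimension $O(\Lambda^n)$. Outside an event of probability $O(h^\infty)$, the functional $\langle W,\cdot\rangle_\sigma$ has norm at most $h^{-\gamma}$ on all these spaces. Then $\mathcal R_{\psi_\Phi}\geq1-2h^\gamma$.

On passing from $z$ to $\Theta z$, the factor $\zeta\chi$ changes by $O(h^\gamma)$. By Lemma~\ref{pert}(ii), $\pi_x(u_\iota)$ and $\tau$ change by factors $1+O(\eta^{-1}h^{\gamma/2})$. The functional $\Psi\mapsto T_\Psi(u_\iota,u_\iota)$ changes by $O(h^{\gamma/2}\|u_\iota\|_x^2\|\Psi\|_\infty)$. With $\epsilon_0=h^{\gamma/3}$, the convex set $\cC'$ attached to $\Theta z$ therefore satisfies
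\[
\Phi_0+(1-\epsilon_0)(\cC-\Phi_0)\subset\cC'\subset\Phi_0+(1+\epsilon_0)(\cC-\Phi_0).
\]
The two outer sets do not depend on $\Phi$, and their volumes are $(1+O(\Lambda^n\epsilon_0))\vol\cC$. For $\Phi$ in the smaller one we thus have
\[
\mathcal F(\Theta z)\mathcal R_{\psi_\Phi}\geq\delta\big(\zeta(w)\chi(E_\iota)-\eta\big)\frac{\pi_x(u_\iota)}{\vol\cC}.
\]
It follows that $\|\fm-\fm'\|=O(\eta^{1/2})$. In other words, for bounded $Y$,
\begin{equation}\label{invariance}
\int Y\circ\Theta\,d\fm=\int Y\,d\fm+O(\eta^{1/2}\|Y\|_\infty).
\end{equation}

\emph{Step 2: the neighbors do not move.} Call $z$ \emph{quiet} if $\iota$ has at most $\eta^{-3/2}$ neighbors $\iota'$, and these satisfy
\[
\sum_{\iota'}\sum_\pm|E_{\iota'}(w\pm\psi_\Phi)-E_{\iota'}(w)|\leq\eta^{1/2}\delta .
\]
We claim that the tuples which are not quiet have $\fm$-measure $O(\eta^{1/2})$.

An isolated level has no neighbor in its own sector. By Lemma~\ref{parallel}, we may therefore consider only neighbors whose vector $k'$ is linearly independent of $k$. Now $\mathcal F$ depends on $\cL$ only through $k$. So by \eqref{rogers}, under $\int d\fm$ the sum over these $\iota'$ can be replaced by $\frac12h^{-m}\int d\xi'\sum_{i'}$.

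By Lemma~\ref{density}, the integral of the number of such neighbors is $O(L)$. Hence this number exceeds $\eta^{-3/2}$ on a set of measure $O(\eta^{1/2})$. Exchanging the roles of $\iota$ and $\iota'$ and using \eqref{noniso}, we see that a non-isolated neighbor exists only on a set of measure $O(Lh^{c_*})$. By \eqref{cancel}, outside a further set of measure $O(L\eta^{-7}h^{\gamma/4})$, every neighbor has $\omega_{\iota'}\leq h^{\gamma/2}$ and $\tau\|u_{\iota'}\|_x^2\leq h^{-\gamma/4}\delta$. Lemma~\ref{pert} then gives
\[
|E_{\iota'}(w\pm\psi_\Phi)-E_{\iota'}(w)|\leq|T_\Phi(u_{\iota'},u_{\iota'})|+Ch^{\gamma/4}\delta .
\]

It remains to bound the first order terms. Write $\xi'=\sqrt\nu\,\theta$ with $|\theta|=1$. Each $E_{i'}$ increases in $\nu$ at a rate comparable to $1$, so we can use $E'=E_{i'}$ as a variable in place of $\nu$. It ranges over an interval of length $4L\delta$ that does not depend on $x$ or $\Phi$.

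For fixed $E'$ and $\theta$, the isolated levels that occur have different values of $\nu$. Their eigenfunctions $v_j$ are therefore orthogonal for the weight $U_\theta\rho$, and there are $O(h^{-n})$ of them. By Lemma~\ref{local}(c) and \eqref{mass},
\begin{align*}
\sum_x\pi_x(u_\iota)\sup_{\Phi\in\cC}\sum_j|T_\Phi(v_j,v_j)|
&\leq C\eta^{-8}\Lambda^{-1/3}\delta\sum_x\Big(\Lambda^n+\sum_j\|v_j\|_x^2\Big)\\
&\leq C\eta^{-8}\Lambda^{-1/3}\delta h^{-n}.
\end{align*}
Multiply by $Ch^{-m}L\delta$. We find that the $\fm$-integral of $\sum_{\iota'}|T_\Phi(u_{\iota'},u_{\iota'})|$ is $O(\eta^{-9}\Lambda^{-1/3}\delta)=O(\eta\delta)$. Markov's inequality proves the claim.

\emph{Step 3.} By Steps 1 and 2, outside a set of $\fm$-measure $O(\eta^{1/2})$, the pair $(\iota,x)$ is good and both $z$ and $\Theta z$ are quiet. A level contributes to $Z_\iota(y')$ at $z$, or to $Z_\iota(y)$ at $\Theta z$, only if it is a neighbor of $\iota$ there. Such levels number at most $2\eta^{-3/2}$, and their total displacement is at most $2\eta^{1/2}\delta$. With \eqref{move} this gives
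\[
(HZ_\iota(y))(\Theta z)=(HZ_\iota(y'))(z)+O(\eta^{1/2}).
\]
The lemma follows from \eqref{Im} and \eqref{invariance}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $D_L(E)=(2L)^{-1}\#\{\iota:|E_\iota-E|\leq L\delta\}$. We first show that
\begin{equation}\label{meso}
\EE\int\chi(E)\,|D_L(E)-D(E,w)|\,dE=O(\eta^{1/2}).
\end{equation}
For fixed $w$, the mean of $D_L(E)$ over $\cL$ is $D+O(h^c)$ by Lemma~\ref{density}. By \eqref{noniso}, the non-isolated levels contribute $O(h^{c_*})$ to $\EE\int\chi D_L$. Each sector has at most one isolated level in the window. So by \eqref{variance}, the contribution of the isolated levels has variance $O(1/L)$ over $\cL$. This proves \eqref{meso}.

Let $\varphi$ be as in Lemma~\ref{station}, with $\int\varphi=O(1)$, and put
\[
\cM_\varphi(E)=\exp\Big(D(E,w)\int\varphi\Big)\prod_\iota\Big(1-\varphi\Big(\frac{E_\iota-E}\delta\Big)\Big).
\]
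For $0\leq s\leq1$, form $I(y)$ with $s\varphi$ in place of $\varphi$ and with $H=\exp(sD\int\varphi)$. Differentiate the product, and substitute $E=E_\iota-\delta y$ in the term belonging to $\iota$. This gives
\[
\frac d{ds}\,\EE\int\chi\cM_{s\varphi}\,dE=\Big(\int\varphi\Big)\EE\int\chi D\cM_{s\varphi}\,dE-\int\varphi(y)I(y)\,dy+O(L\delta).
\]
By Lemma~\ref{station}, we may replace $I(y)$ by its average over $[-L,L]$ at a cost $O(\eta^{1/2})$. In that average, undo the substitution and restore the factor omitted from $Z_\iota$, which costs $O(L^{-1}\int\varphi)$. We get
\[
\frac1{2L}\int_{-L}^LI(y)\,dy=\EE\int\chi D_L\cM_{s\varphi}\,dE+O(\eta).
\]
By \eqref{meso} the derivative is $O(\eta^{1/2})$. Since $\cM_0=1$,
\begin{equation}\label{laplace}
\EE\int\chi\,(\cM_\varphi-1)\,dE=O(\eta^{1/2}).
\end{equation}

We now pass to almost sure convergence. Fix a compactly supported Lipschitz function $\varphi:\R\to[0,1]$. Write $\varphi_y=\varphi(\cdot-y)$, and let $\overline{\cM}$ be the average of $\cM_{\varphi_y}$ over $0\leq y\leq L/2$. Unless $|y-y'|=O(1)$, the supports are disjoint and $\cM_{\varphi_y}\cM_{\varphi_{y'}}=\cM_{\varphi_y+\varphi_{y'}}$. Applying \eqref{laplace} to $\varphi_y$ and to $\varphi_y+\varphi_{y'}$, we obtain
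\[
\EE\int\chi\,(\overline{\cM}-1)^2\,dE=O(h^{\varepsilon/2}).
\]
This is summable along $h=2^{-j}$, and $K$ is arbitrary. So almost surely $\overline{\cM}\to1$ in $L^2([1,4])$ along this sequence. Translating $E$ by $O(L\delta)$ has a negligible effect on integrals over intervals. Hence almost surely, uniformly over intervals $I\subset[1,4]$,
\[
\int_I\prod_\iota\Big(1-\varphi\Big(\frac{E_\iota-E}\delta\Big)\Big)dE\longrightarrow\int_Ie^{-D(E,w)\int\varphi}\,dE .
\]

Take a countable family of $\varphi$ that determines convergence of point processes. We conclude that, for $E$ uniform in $[1,4]$, the pair formed by $E$ and $\{(E_\iota-E)/\delta\}_\iota$ converges in law to $E$ and a Poisson process of intensity $D(E,w)$.

The rescaled position of the energy $E$ is $c_wE^{(n+m)/2}/\delta$, whose derivative is $D/\delta$. So in the rescaled variable the limit has intensity one and is independent of $E$. The windows $\lambda\in[4^j,4^{j+1}]$ cover $[1,\infty)$. For any $X$, all but a small proportion of $[0,X]$ lies in boundedly many of them. This gives the Poisson limit for the levels as $X\to\infty$.

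Finally, the sector $k=0$ has $O(h^{-n})=o(1/\delta)$ eigenvalues in each window and does not affect the limit. The limit has no multiple points, so it is also the limit for the distinct eigenvalues.
\end{proof}

\begin{corollary}\label{cor1}
Let $f_0>0$ be H\"older continuous on $B$. For almost every flat torus $F$ of dimension $m\geq3$ and almost every $W$, the warped product $B\times_{f_0e^W}F$ is Poissonian. Every Poissonian metric satisfies \eqref{spacing}, and $\#\{j:x_j\leq X\}\sim X$.
\end{corollary}

\begin{proof}
For the first assertion take $Q=cf_0^2I$ with $c>0$. For the second, the probability that $[t,t+s]$ contains no $x_j$ is $X^{-1}\sum_{x_{j+1}\leq X}(x_{j+1}-x_j-s)_++o(1)$, and it tends to $e^{-s}$. The sums are convex in $s$, so their derivatives converge too:
\[
X^{-1}\#\{j:\ x_j\leq X,\ x_{j+1}-x_j>s\}\to e^{-s}.
\]
By Weyl's law there are $X+o(X)$ levels up to $X$. Letting $s\to0$ gives $\#\{j:x_j\leq X\}\sim X$, and \eqref{spacing} follows.
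\end{proof}

\begin{corollary}\label{cor2}
For $k\leq m-1$, the Poissonian metrics are dense among the $G$-invariant $C^k$ metrics on $B\times\T^m$. In particular, for every $k\geq2$ there is a closed $C^k$ Riemannian manifold that satisfies \eqref{spacing} and whose geodesic flow has positive topological entropy.
\end{corollary}

\begin{proof}
Approximate the given metric by a smooth one and take $k<r<m$. With positive probability $W$ is small in $C^k$, and $S$ may be taken close to $I$. For the last assertion let $B$ be a hyperbolic surface. It embeds as a component of the fixed set of the inversion, and so is totally geodesic.
\end{proof}

The bound on the regularity is not an artifact of the proof. For smoother metrics, time reversal can produce very close pairs within one sector, a phenomenon that goes back to Shnirelman~\cite{Sh}.

\begin{proposition}\label{sharp}
If $B$ is a circle and $Q$ is of class $C^{m+1}$, then $g_B+Q$ is not Poissonian.
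\end{proposition}

\begin{proof}
Here $\delta=h^{m+1}$. There are at least $ch^{-m}$ sectors with $U\leq\frac12$; consider one of them, and let $E\in[1,4]$. Mollify $\rho$ and $U$ at scale $h$, with a kernel whose higher moments vanish. This changes them by $o(\delta)$. The new derivatives of order $j$ are $O(1)$ for $j\leq m+1$, and $o(h^{m+1-j})$ for $j>m+1$. These bounds are uniform in the sector.

For a function $p>0$ put $a=(\rho p)^{-1/2}$. The functions $a\exp(\pm\frac ih\int p)$ solve the mollified equation exactly if $U$ is replaced by $U+V$, where
\[
V=E-U-p^2+h^2\frac{(\rho a')'}{\rho a}.
\]
Solve $V=0$ formally by $p=\sqrt{E-U}+h^2p_1+h^4p_2+\cdots$, and keep the powers of $h$ up to $m+1$. Then $V$ is bounded by finitely many terms of the form $h^l$ times a product of derivatives of $\rho$ and $U$ of total order $l\geq m+2$. So $V=o(\delta)$.

The condition $\int_Bp\in2\pi h\Z$ holds for at least $c/h$ values of $E$, at mutual distance at least $ch$. Each is a double eigenvalue of a problem whose coefficients differ from the true ones by $o(\delta)$. By min--max, the sector has two eigenvalues within $o(\delta)$ of it. Thus a positive proportion of the levels have another level within $o(1)$ mean spacings. By Corollary~\ref{cor1}, this is impossible for a Poissonian metric.
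\end{proof}

Our argument does not cover the borderline case $k=m$, tori of dimension one or two, or nonabelian fibers. It also does not cover torus bundles with a curved connection. There the eigenfunctions of a sector are complex, and Lemma~\ref{local}(b) fails for those that look locally like a single plane wave.

\end{document}
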